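\documentclass{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\def\fg{{\mathfrak g}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cF{{\mathcal F}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\vep{\varepsilon}

\title[Generating sets with a prescribed growth rate]{Finiteness of generating sets with a prescribed growth rate for lattices and simple linear groups}
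\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the exponential growth rates of finitely generated Zariski dense subgroups of simple algebraic groups in characteristic zero, such as $\SL_d(\ZZ)$. We prove that every real number is the growth rate of only finitely many generating sets, up to automorphism. This extends the finiteness theorem of Fujiwara and Sela from hyperbolic groups and rank one lattices to irreducible lattices of any rank.
\end{abstract}

\maketitle

\section{Introduction}\label{s.1}
Let $S$ be a finite subset of a group. Throughout the paper such sets are symmetric and contain the identity. The number
$$
e(S):=\lim_{m\to\infty}|S^m|^{1/m}
$$
is called the \emph{growth rate} of $S$. Its dependence on the generating set of a fixed group has been studied since the questions of Grigorchuk and de la Harpe~\cite{GH}. For linear groups in characteristic zero that are not virtually nilpotent, Eskin, Mozes and Oh~\cite{EMO} proved that it stays away from $1$.

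This paper concerns the extent to which $e(S)$ determines $S$. Fujiwara and Sela~\cite{FS} discovered that the growth rates of a non-elementary hyperbolic group behave like the volumes of hyperbolic $3$-manifolds. They form a well-ordered set, and each value is taken by only finitely many generating sets up to automorphism. Fujiwara~\cite{Fuj} extended this to a class of acylindrically hyperbolic groups that includes the rank one lattices. For free groups, the generating sets realizing the first few values are determined in~\cite{FKT}. The proof of finiteness has three ingredients:
\begin{enumerate}[label={(\Roman*)}]
\item a bound on $e(S)$ gives a bound on $|S|$, so that a sequence of generating sets with the same growth rate subconverges to a limit group;
\item growth rates are continuous along such a sequence;
\item the limit group grows strictly faster than the terms of the sequence.
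\end{enumerate}

In~\cite{FS,Fuj} all three come from an action on a Gromov hyperbolic space. Lattices in simple Lie groups of higher rank have no non-elementary action of this kind~\cite{Ha}. Linear groups and lattices are listed among the open cases at the end of~\cite{FS}, where it is asked whether their growth rates are well ordered, or at least have a minimum. The goal of this paper is to prove the remaining half of the Fujiwara--Sela picture, the finiteness of the multiplicities, in arbitrary rank.

Let $\fg$ be a complex simple Lie algebra and let $G$ be the identity component of $\Aut(\fg)$.

\begin{definition}\label{d.simple}
A finitely generated group $\Gamma\subset\GL_d(\CC)$ is \emph{of simple type} if, for some $\fg$, there is a homomorphism $\rho:\Gamma\to\Aut(\fg)$ with finite kernel such that $\rho(\Gamma)\cap G$ is Zariski dense in $G$. A finite set $S\subset\Gamma$ is \emph{dense} if $\rho(\langle S\rangle)\cap G$ is Zariski dense in $G$. Two finite sets $S,S'$ are \emph{isomorphic} if some isomorphism $\langle S\rangle\to\langle S'\rangle$ maps $S$ onto $S'$.
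\end{definition}

Every finitely generated subgroup of $\GL_d(\CC)$ whose Zariski closure has a simple Lie algebra is of simple type. It need not be discrete or arithmetic. We prove the following.

\begin{main}\label{m.1}
Let $\Gamma$ be of simple type. For every real number $r$, the dense sets $S\subset\Gamma$ with $e(S)=r$ fall into finitely many isomorphism classes. In particular, up to $\Aut(\Gamma)$, only finitely many generating sets of $\Gamma$ have growth rate $r$.

More precisely, every infinite sequence of pairwise non-isomorphic dense sets has a subsequence along which the growth rate is strictly increasing.
\end{main}

\begin{corollary}\label{c.lattice}
Let $\Gamma$ be an irreducible lattice in a connected linear semisimple Lie group without compact factors, for example $\SL_d(\ZZ)$ with $d\ge2$. Then each growth rate of $\Gamma$ is realized by only finitely many generating sets up to automorphism.
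\end{corollary}

The last sentence of Theorem~\ref{m.1} also rules out strictly decreasing sequences of growth rates. So it contains the answer to the ordering question of~\cite{FS} for these groups.

Ingredient (III) is supplied by the next theorem. In the terminology of~\cite{GH}, it says that groups of simple type are growth tight for every generating set. For hyperbolic groups this is due to Arzhantseva and Lysenok~\cite{AL1}; see~\cite{ACT} for actions with a contracting element. We must apply it to limit groups, which are in general defined over transcendental fields, even when $\Gamma=\SL_d(\ZZ)$.

\begin{main}\label{m.2}
Let $\Gamma$ be of simple type, $S$ a finite generating set, and $H\lhd\Gamma$ a normal subgroup not contained in $\ker\rho$. Then the image $\bar S$ of $S$ in $\Gamma/H$ satisfies $e(\bar S)<e(S)$.
\end{main}

Ingredients (I) and (II) both follow from one estimate, whose constant does not depend on $S$. For hyperbolic groups, (I) is proved in~\cite{AL2}.

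\begin{main}\label{m.3}
Let $\Gamma$ be of simple type. There is $C>0$ such that every dense set $S\subset\Gamma$ satisfies
$$
|S^m|\le (Cm)^C\,e(S)^{m+C}\qquad\text{for all } m\ge1 .
$$
\end{main}

To prove Theorem~\ref{m.3} we glue pairs of elements from a large part of the ball $S^m$ with a word of bounded length, and show that the two pieces can be recovered from the product. For a fixed discrete group, a gluing of this kind is Quint's generic product~\cite{Qu}. Here it has to be uniform over generating sets of arbitrarily large norm, possibly degenerating towards a wall of the Weyl chamber. We obtain this by replacing the geometric separators of~\cite{FS} with arithmetic ones. Escape from subvarieties and heights are used in the spirit of~\cite{EMO,Br}.

Theorem~\ref{m.2} follows the usual plan of inserting elements of $H$ into geodesic words. The new point is that distinct insertion positions give distinct elements often enough. This comes from Ramsey's theorem and proximal dynamics as in~\cite{Ti,AMS}.

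Simplicity cannot be weakened to semisimplicity in Theorem~\ref{m.1}; see Remark~\ref{r.product}. We do not treat positive characteristic, and the proof gives no explicit bound on the multiplicities.

\section{Preliminaries}\label{s.2}
This section fixes notation and collects standard facts.

\subsection{Growth rates}
By submultiplicativity, $e(S)^m\le|S^m|$ for all $m$. If $\langle S\rangle$ is infinite, then for the same reason the sphere $S^m\setminus S^{m-1}$ has at least $e(S)^m$ elements. A homomorphism does not increase growth rates, and it preserves them if its kernel is finite.

\subsection{The group $G$}\label{s.2.2}
Write $V=\fg$ and $n=\dim V$. In a Chevalley basis, $\Aut(\fg)$ and $G\subset\SL_n$ are defined over $\QQ$, and $G$ is split. We use the following facts.
\begin{itemize}
\item The index of $G$ in $\Aut(\fg)$ is at most $6$. The only closed normal subgroups of $G$ are $\{1\}$ and $G$.
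\item The module $V$ is irreducible, and the only scalar matrix in $\Aut(\fg)$ is $1$. Hence the centralizer of $G$ in $\Aut(\fg)$ is trivial.
\item All $G$-modules are completely reducible, and the irreducible ones are defined over $\QQ$. The weights of a non-trivial irreducible module span a subgroup of finite index in the character group of a maximal torus.
\item If $W_1,\dots,W_s$ are pairwise non-isomorphic irreducible modules, then every Zariski dense subgroup of $G$ spans $\prod_i\End(W_i)$.
\item There is a non-zero regular function $\Delta$ on $G$ such that $g$ is semisimple whenever $\Delta(g)\ne0$.
\end{itemize}

\subsection{Heights}\label{s.2.3}
We normalize the absolute values $|\cdot|_v$ of a number field $k$ so that they extend the usual ones on $\QQ$. The height of a vector or matrix $a=(a_i)$ over $k$ is
$$
h(a)=\sum_v\frac{[k_v:\QQ_v]}{[k:\QQ]}\log\max\{1,\max_i|a_i|_v\}.
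$$
It does not depend on $k$. The following properties can be found in~\cite[Chapter 1]{BG}.
\begin{enumerate}[label={(H\arabic*)}]
\item For non-zero numbers, $h(\mu^p)=|p|h(\mu)$ and $h(\mu\mu')\le h(\mu)+h(\mu')$. For matrices of size at most $s$, $h(ab)\le h(a)+h(b)+\log s$. The value at $a$ of a fixed rational function over $\QQ$ has height $O(h(a)+1)$, and so do the roots of a monic polynomial of fixed degree with coefficient vector $a$.
\item If $a\in k^\times$, then $\big|\log|a|_v\big|\le[k:\QQ]\,h(a)$ for every $v$.
\item If $a\in\cO_k[1/N]$ and $\Sigma$ is the set of places that are archimedean or divide $N$, then $h(a)\le\sum_{v\in\Sigma}\log^+|a|_v$.
\item For each $s$ there are $\vep_0>0$ and $M\ge1$ such that every non-zero algebraic number of degree at most $s$ and height less than $\vep_0$ is an $M$-th root of unity.
\end{enumerate}

\subsection{Escape from subvarieties}
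Let $\cF_\delta$ be the space of functions on $G$ given by polynomials of degree at most $\delta\ge1$ in the matrix entries. It is invariant under translations. Part (1) below is a form of the escape lemma of~\cite{EMO}.

\begin{lemma}\label{l.escape}
Let $T\subset G$ generate a Zariski dense subgroup, and let $q=\dim\cF_\delta$.
\begin{enumerate}
\item No non-zero function in $\cF_\delta$ vanishes on $T^q$.
\item For every $Q$ there is $m_0$, depending only on $\fg,\delta,Q$, and a subset $F\subset T^{m_0}$ with $Q$ elements such that each non-zero function in $\cF_\delta$ vanishes at fewer than $q$ points of $F$.
\end{enumerate}
\end{lemma}
The subset $F$ is not required to be symmetric.
\begin{proof}
The spaces $I_m\subset\cF_\delta$ of functions vanishing on $T^m$ decrease with $m$. If $I_m=I_{m+1}$, then $I_m$ is invariant under translation by $T$. Its elements then vanish on $\langle T\rangle$, so $I_m=0$. This proves (1).

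For (2), we add points one at a time, keeping any $q$ or fewer of the evaluation functionals linearly independent. For each set of at most $q-1$ points already chosen, pick a non-zero function in $\cF_\delta$ vanishing on it. The product of these functions is non-zero because $G$ is irreducible, and it has degree at most $2^Q\delta$. By (1) it is non-zero at a word of bounded length, which we take as the next point.
\end{proof}

\subsection{Specialization}
\begin{lemma}\label{l.spec}
Let $R\subset\CC$ be a finitely generated ring. There are $D,N\ge1$ such that, for every non-zero $a\in R$, there are a number field $k$ of degree at most $D$ and a ring homomorphism $\varphi:R\to\cO_k[1/N]$ with $\varphi(a)\ne0$. In particular, every algebraic number in $R$ is integral over $\ZZ[1/N]$.
\end{lemma}
\begin{proof}
By Noether normalization, for suitable $N$ and $D$ the ring $R[1/N]$ is generated by $D$ elements as a module over a polynomial ring $\ZZ[1/N][t_1,\dots,t_s]$. The element $a$ satisfies a monic equation over this ring whose constant term is a non-zero polynomial. Evaluate at a point of $\ZZ^s$ where that polynomial is non-zero, and extend the evaluation to a homomorphism $\varphi:R[1/N]\to\overline\QQ$. Its image is a $\ZZ[1/N]$-module with $D$ generators, which gives the first claim. If $a$ is algebraic, then $\varphi(a)$ is one of its conjugates, which gives the second.
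\end{proof}

\section{Choice of the parameters}\label{s.3}
From here until the end of Section~\ref{s.6.1} we fix $\fg,D,N$, a number field $k$ of degree at most $D$, and a dense set $S\subset\Aut(\fg)$ with entries in $\cO_k[1/N]$. A \emph{constant} is a positive number that depends only on $\fg,D,N$. The letter $C$ and the notation $O(\cdot)$ refer to constants. Let $\Sigma$ be as in (H3); its cardinality is bounded by a constant.

The group $\langle S\rangle\cap G$ has index at most $6$ in $\langle S\rangle$, so its cosets have representatives in $S^5$. Put $T=S^{11}\cap G$. Rewriting words through these representatives gives
\begin{equation}\label{e.T}
S^m\cap G\subset T^m,\qquad |S^m|\le 6\,|S^{m+5}\cap G|.
\end{equation}
In particular $T$ generates a Zariski dense subgroup of $G$.

Let $\cW_j$ be the set of isomorphism classes of irreducible constituents of $\wedge^jV$, and let $\cW=\bigcup_{j=1}^n\cW_j$. Choose $\delta$ so that $\cF_\delta$ contains $\Delta$, the matrix coefficients of every $\wedge^jV$, and those of $\End(V)$ under conjugation. Put $q=\dim\cF_\delta$. Let $F\subset T^{m_0}$ be given by Lemma~\ref{l.escape}(2) with
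$$
|F|=q\,(|\cW||\Sigma|+2).
$$
We may take $m_0\ge1$ to be a constant. Any $q$ elements of $F$ span $\End(W)$ for each $W\in\cW$, and they also span $\cA_j:=\prod_{W\in\cW_j}\End(W)$ for each $j$.

The one parameter that depends on $S$ is the scale
\begin{equation}\label{e.tau}
\tau=1+\max\{h(\tr g):g\in T^{4nm_0}\}.
\end{equation}
We write $A\lesssim B$ if $A\le e^{C\tau}B$, and $A\asymp B$ if $A\lesssim B\lesssim A$.

Let $g\in T^{4m_0}$. The traces of $g,\dots,g^n$ have height at most $\tau$, so the eigenvalues of $g$ have height $O(\tau)$. Hence $\tr_W(g)\in k$ has height $O(\tau)$ for every $W\in\cW$. Now suppose that a subset of $F$ is a basis of $\End(W)$ or of $\cA_j$. Its Gram matrix for the non-degenerate form $\tr_W(ab)$, respectively $\sum_{W\in\cW_j}\tr_W(ab)$, has height $O(\tau)$. By (H1) and (H2),
\begin{equation}\label{e.gram}
\begin{gathered}
\text{the entries of the inverse Gram matrix have height $O(\tau)$,}\\
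\text{and absolute value $\lesssim1$ at every $v\in\Sigma$.}
\end{gathered}
\end{equation}

\section{Norms and heights at the scale $\tau$}\label{s.4}
In this section we build norms, adapted to $S$, for which the usual inequalities hold up to a factor $e^{C\tau}$. For $W\in\cW$, $v\in\Sigma$ and $a\in\End(W\otimes k_v)$, let
$$
\|a\|_{W,v}=\max_{f\in F}|\tr_W(af)|_v .
$$
Given a basis of $V\otimes k_v$, we use the Euclidean or Hermitian norm if $v$ is archimedean and the supremum norm otherwise. The operator norm on $\wedge^jV$ is written $\|\wedge^jg\|_v$. It is the product of the $j$ largest singular values of $g$.

\begin{lemma}\label{l.norm}
Let $v\in\Sigma$ and $W\in\cW$, and write $\|\cdot\|=\|\cdot\|_{W,v}$.
\begin{enumerate}
\item We have $\|ab\|\lesssim\|a\|\|b\|$, and $\big|\log\|g\|\big|\le Cm\tau$ for $g\in T^m$, $m\ge1$.
\item For any $a,b$, all but at most $q-1$ elements $f\in F$ satisfy $\|afb\|\gtrsim\|a\|\|b\|$.
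\item There is a basis of $V\otimes k_v$ in which, for all $j$ and all $g\in G(k_v)$,
$$
\|\wedge^jg\|_v\asymp\max_{W'\in\cW_j}\|g\|_{W',v}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By~\eqref{e.gram}, the coordinates of $a$ in any basis taken from $F$ are $\lesssim\|a\|$. Since $|\tr_W(ff'f'')|_v\lesssim1$ for $f,f',f''\in F$, the first inequality follows. We also have $\|g\|\lesssim1$ for $g\in T$, which gives the upper bound on $T^m$. Some $\tr_W(f)$ is non-zero, so $\|1\|\gtrsim1$ by (H2). The lower bound follows from $\|1\|\lesssim\|g\|\|g^{-1}\|$.

(2) Any $q$ elements of $F$ contain a basis $F'$ of $\End(W)$. Its dual basis $(f^*)$ for the trace form satisfies $\|f^*\|\lesssim1$ by~\eqref{e.gram}. The identity $\sum_{f\in F'}f\,y\,f^*=\tr_W(y)\cdot1$ holds for every pair of dual bases, as one checks on matrix units. Hence, for each $f_1\in F$,
$$
\sum_{f\in F'}(afb)\,f_1f^*=\tr_W(bf_1)\,a .
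$$
Taking norms and maximizing over $f_1$ gives $\|a\|\|b\|\lesssim\max_{f\in F'}\|afb\|$. So there cannot be $q$ exceptions.

(3) Start with the standard norm $|\cdot|$ on $k_v^n$. Let $|\xi|'$ be $\max_{f\in F}|f\xi|$ if $v$ is non-archimedean, and $(\sum_{f\in F}|f\xi|^2)^{1/2}$ otherwise. In both cases $|\cdot|'$ is the standard norm of some basis, and we take that basis. A product of two elements of $F$ is a linear combination of $F$ in $\End(V)$ with coefficients $\lesssim1$. Therefore $\|f\|_v\lesssim1$, and so $\|\wedge^jf\|_v\lesssim1$, for every $f\in F$.

By~\eqref{e.gram}, the image of $g$ in $\cA_j$ is a linear combination of $F$ with coefficients $\lesssim\max_{W'}\|g\|_{W',v}$. This gives one inequality. For the other, the eigenvalues of $gf$ on $W'$ are eigenvalues of $\wedge^j(gf)$. They are therefore $\lesssim\|\wedge^jg\|_v$.
\end{proof}

We fix these bases from now on. The next lemma says that a factorization without cancellation is almost determined by the singular values of its first factor.

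\begin{lemma}\label{l.diamond}
Let $\Theta\ge1$, and let $z=xy=x'y'$ with $x,y,x',y'\in\SL_n(k_v)$. Suppose that for all $j$,
\begin{gather*}
\|\wedge^jx\|_v\|\wedge^jy\|_v\le\Theta\|\wedge^jz\|_v,\qquad
\|\wedge^jx'\|_v\|\wedge^jy'\|_v\le\Theta\|\wedge^jz\|_v,\\
\Theta^{-1}\le\|\wedge^jx\|_v/\|\wedge^jx'\|_v\le\Theta .
\end{gather*}
Then $\|x^{-1}x'\|_v\le C\,\Theta^{n+2}$.
\end{lemma}
\begin{proof}
We drop the subscript $v$. Multiplying $x,x'$ on the left and $y,y'$ on the right by isometries, we may assume that $z$ is diagonal with entries of non-increasing absolute value. All determinants still have absolute value $1$. Let $b=\operatorname{diag}(b_1,\dots,b_n)$ be the diagonal factor in the Cartan decomposition of $x$, with $|b_1|\ge\dots\ge|b_n|$. Define $b'$ in the same way for $x'$.

Let matrices act on row vectors, and let $E_j$ be the span of $e_j,\dots,e_n$. The map $z$ multiplies volume on $E_j$ by $\|\wedge^{j-1}z\|^{-1}$. Since $x=zy^{-1}$ and $\|\wedge^{n-j+1}y^{-1}\|=\|\wedge^{j-1}y\|$, the singular values $s_1\ge\dots\ge s_{n-j+1}$ of $x|_{E_j}$ satisfy
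$$
s_1\cdots s_{n-j+1}\le\frac{\|\wedge^{j-1}y\|}{\|\wedge^{j-1}z\|}\le\frac{\Theta}{\|\wedge^{j-1}x\|}=\Theta\,|b_j\cdots b_n| .
$$
On the other hand, $s_2\cdots s_{n-j+1}$ is the volume distortion of $x$ on a subspace of dimension $n-j$. It is therefore at least $|b_{j+1}\cdots b_n|$. Hence $s_1\le\Theta|b_j|$, and the $j$-th row of $x$ has norm at most $\Theta|b_j|$.

It follows that $\|b^{-1}x\|\le C\Theta$, and by Cramer's rule $\|(b^{-1}x)^{-1}\|\le C\Theta^{n-1}$. The same bounds hold for $x'$, and $\|b^{-1}b'\|\le\Theta^2$. To conclude, write
$$
x^{-1}x'=(b^{-1}x)^{-1}(b^{-1}b')(b'^{-1}x').\qedhere
$$
\end{proof}

Let $\cA=\End(V)\otimes\overline\QQ$, with the action $g\cdot c=gcg^{-1}$. Fix a basis of $\cA$ contained in $F$. \emph{Heights of elements of $\cA$, and of operators on $\cA$, are computed in this basis.}

\begin{lemma}\label{l.height}
The following hold.
\begin{enumerate}
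\item For $g\in T^m$, the operator $c\mapsto g\cdot c$ has height at most $Cm\tau$.
\item If $F'\subset F$ has at least $q$ elements, then $h(c)\le C(\tau+\max_{f\in F'}h(\tr cf))$.
\item The eigenvalues of $c\in\cA$ have height at most $C(h(c)+\tau)$.
\item If $c\in\langle T\rangle$, $E\ge1$ and $\|c\|_v\le e^{E\tau}$ for all $v\in\Sigma$, then $h(c)\le CE\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $g\in T$, the operator in (1) is obtained from the numbers $\tr(gfg^{-1}f')$ and the inverse Gram matrix. So it has height $O(\tau)$, and (1) follows from (H1). In the same way, the structure constants of $\cA$ have height $O(\tau)$, and so do the changes of basis between subsets of $F$. This gives (2), and it gives (3) by computing the traces of $c,\dots,c^n$. In (4), the numbers $\tr(cf)$ lie in $\cO_k[1/N]$ and are $\lesssim e^{E\tau}$ at all $v\in\Sigma$. Apply (H3) and (2).
\end{proof}

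\section{Separators of bounded length}\label{s.5}
We now construct words $u$ such that no non-trivial element $c$ has small height together with $u\cdot c$. They play the role of the small cancellation words in~\cite{FS}. The first step is to find one element whose eigenvalues see the scale $\tau$.

\begin{lemma}\label{l.w}
There is a semisimple element $w_0$, of $T$-length bounded by a constant, that has an eigenvalue of height at least $\tau$.
\end{lemma}
\begin{proof}
We first find an element $g$ of bounded length with an eigenvalue $\mu$ such that $h(\mu)\ge\tau/C$. If $\tau\ge2(1+\log n)$, an element realizing the maximum in~\eqref{e.tau} has an eigenvalue of height at least $\tau/2n$. Otherwise $\tau$ is bounded by a constant, and we take $\vep_0,M$ from (H4) with $s=Dn$. Some entry of $(g^M-1)^n$ is a non-zero function on $G$. By Lemma~\ref{l.escape}(1), it is non-zero at an element $g$ of bounded length. This $g$ has an eigenvalue of height at least $\vep_0$.

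Let $J\ge1$. The function $\Delta(g^J\,\cdot)$ is a non-zero element of $\cF_\delta$. So the set $F'$ of those $f\in F$ for which $g^Jf$ is semisimple has at least $q$ elements. By Lemma~\ref{l.height}(2) and (3),
$$
J\,h(\mu)\le C\Big(\tau+\max_{f\in F'}h(\tr g^Jf)\Big),
$$
with $C$ independent of $J$. If $J$ is a large enough constant, some $w_0=g^Jf$ with $f\in F'$ has $h(\tr w_0)\ge n\tau+\log n$. One of its eigenvalues then has height at least $\tau$.
\end{proof}

For $f\in F$, the element $w=f^{-1}w_0f$ acts diagonalizably on $\cA$. Let $\pi_\mu$ be the projection to the eigenspace with eigenvalue $\mu$. By Lemma~\ref{l.height}(1) and Lagrange interpolation, $h(\pi_\mu)=O(\tau)$. Hence there is a constant $C_1\ge1$ with the following property, for all $E\ge1$ and all integers $p\ge1$:
\begin{equation}\label{e.harmless}
\begin{gathered}
\text{if $h(c)\le E\tau$, and $p\,h(\mu)\le E\tau$ whenever $\pi_\mu c\neq0$,}\\
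\text{then $h(w^{-p}\cdot c)\le C_1E\tau$.}
\end{gathered}
\end{equation}

\begin{lemma}\label{l.see}
There is a constant $\kappa>0$ such that, for every non-scalar $c\in\cA$, there are $w=f^{-1}w_0f$ with $f\in F$ and an eigenvalue $\mu$ of $w$ on $\cA$ satisfying $h(\mu)\ge\kappa\tau$ and $\pi_\mu c\ne0$.
\end{lemma}
\begin{proof}
Choose a maximal torus containing $w_0$. By Lemma~\ref{l.w}, some root $\alpha$ has $h(\alpha(w_0))\ge\tau$. For each non-trivial irreducible submodule of $\cA$, a bounded positive multiple of $\alpha$ is a bounded integer combination of its weights. So $w_0$ has an eigenvalue of height at least $\kappa\tau$ on each such submodule, for a constant $\kappa$.

Let $\pi$ be the projection to the sum of the eigenspaces of $w_0$ whose eigenvalues have height at least $\kappa\tau$. By Schur's lemma, the submodule generated by a non-scalar $c$ contains a non-trivial irreducible submodule. Thus $g\mapsto\pi(g\cdot c)$ is not identically zero on $G$. Its coordinates lie in $\cF_\delta$, so $\pi(f\cdot c)\ne0$ for some $f\in F$. This $f$ works.
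\end{proof}

\begin{lemma}\label{l.key}
For every $E\ge1$ there is an element $u$ of $T$-length at most $CE$ such that every $c\in\cA$ with $h(c)\le E\tau$ and $h(u\cdot c)\le E\tau$ is scalar.
\end{lemma}
\begin{proof}
We prove the following statement by induction on $j=0,\dots,n^2$. For every $E\ge1$ there are an element $u$ of length $O(E)$ and a subspace $U\subset\cA$ such that:
\begin{itemize}
\item if $h(c)\le E\tau$ and $h(u\cdot c)\le E\tau$, then $u\cdot c\in U$;
\item either $U$ consists of scalars, or $\dim U\le n^2-j$.
\end{itemize}
For $j=0$ take $u=1$ and $U=\cA$. The case $j=n^2$ is the lemma.

Assume the statement for $j$. Given $E$, let $u,U$ be the pair associated with $C_1E$. If $U$ consists of scalars, we keep this pair. Otherwise choose a non-scalar $c_0\in U$, and let $w$ be given by Lemma~\ref{l.see} for $c_0$. We will take $u'=w^pu$ for a suitable $p$.

Suppose that $h(c)\le E\tau$ and $h(u'\cdot c)\le E\tau$. Put $c_1=u\cdot c$ and $c_2=w^p\cdot c_1$. By Lemma~\ref{l.height}(1), $h(c_1)=O(E\tau)$. Since $\pi_\mu c_2=\mu^p\pi_\mu c_1$, there is an integer constant $\Lambda$, independent of $p$, such that
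\begin{equation}\label{e.small}
\pi_\mu c_1\ne0\quad\Longrightarrow\quad p\,h(\mu)\le h(\pi_\mu c_1)+h(\pi_\mu c_2)\le\Lambda E\tau .
\end{equation}

Consider the values $p=\lceil2E/\kappa\rceil(2\Lambda)^i$ for $0\le i\le n^2$. Each eigenvalue $\mu$ satisfies $E\tau<p\,h(\mu)\le\Lambda E\tau$ for at most one of them. There are at most $n^2$ eigenvalues, so we can fix a value $p$ for which no eigenvalue does. This $p$ is $O(E)$ and does not depend on $c$. Let $U_0$ be the sum of the eigenspaces of $w$ with $p\,h(\mu)\le E\tau$. Since $p\kappa>E$, we have $c_0\notin U_0$.

By~\eqref{e.small} and the choice of $p$, both $c_1$ and $c_2$ lie in $U_0$. Then~\eqref{e.harmless}, applied to $c_2$, improves our bound on $c_1$ to $h(c_1)\le C_1E\tau$. The induction hypothesis now gives $c_1\in U$. Hence $u'\cdot c$ lies in $w^p\cdot(U\cap U_0)$, whose dimension is smaller than that of $U$.
\end{proof}

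\section{Upper bound on balls}\label{s.6}
\subsection{Gluing over a number field}\label{s.6.1}
\begin{proposition}\label{p.glue}
There is a constant integer $m_1$ such that $|S^m|^2\le(Cm)^C|S^{2m+m_1}|$ for all $m\ge1$.
\end{proposition}
\begin{proof}
By~\eqref{e.T}, it is enough to prove this with $S^m\cap G$ on the left-hand side. Write
$$
\lambda_{W,v}(g)=\tau^{-1}\log\|g\|_{W,v},\qquad \omega_{j,v}(g)=\tau^{-1}\log\|\wedge^jg\|_v .
$$
By Lemma~\ref{l.norm}(1), each $\lambda_{W,v}$ is $O(m)$ on $S^m\cap G$. So there is a set $A\subset S^m\cap G$, with
\begin{equation}\label{e.A}
|A|\ge(Cm)^{-C}|S^m\cap G|,
\end{equation}
on which each $\lambda_{W,v}$ varies by at most $1$. Fix $x_0\in A$.

\emph{Choice of the separator.} Let $C_2\geq1$ be a constant to be specified at the end of the proof. For $K\ge1$, Lemma~\ref{l.key} with $E=C_2K$ gives an element, whose inverse we call $u$. By Lemma~\ref{l.norm}(1), there is a constant $C_3\ge1$, depending on $C_2$, such that $|\lambda_{W,v}(u)|\le C_3K$ for all $W,v$.

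The number of quantities $|\lambda_{W,v}(x_0)-\lambda_{W',v}(x_0)|$ is bounded by a constant. So we can choose $K$ among the powers of $4C_3$, bounded by a constant, such that
\begin{equation}\label{e.gap}
\text{none of these quantities lies in }(K,4C_3K].
\end{equation}
We fix this $K$ and the corresponding $u$, which has bounded length. In the next two steps, the implied constants do not depend on $C_2$, $K$ or $u$.

\emph{Products without cancellation.} Let $x,y\in A$. By Lemma~\ref{l.norm}(2) and the size of $F$, there is $f\in F$ that works for the pair $(x,u)$ for all $W$ and $v$ simultaneously. Likewise there is $f'\in F$ that works for the pair $(xfu,y)$. Then $z=xfuf'y$ satisfies
$$
\lambda_{W,v}(z)\ge2\lambda_{W,v}(x_0)+\lambda_{W,v}(u)-O(1).
$$
Fix $j$ and $v$, and put
\begin{align*}
a&=\max\{\lambda_{W,v}(x_0):W\in\cW_j\},\\
b&=\max\{\lambda_{W,v}(u):W\in\cW_j,\ \lambda_{W,v}(x_0)\ge a-K\}.
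\end{align*}
By~\eqref{e.gap}, any $W\in\cW_j$ with $\lambda_{W,v}(x_0)<a-K$ has $\lambda_{W,v}(x_0)<a-4C_3K$. Since $|\lambda_{W,v}(u)|$ and $|b|$ are at most $C_3K$, it follows that $\lambda_{W,v}(x_0)+\lambda_{W,v}(u)\le a+b$ for every $W\in\cW_j$. Lemma~\ref{l.norm}(1) and (3) now give
\begin{gather*}
\omega_{j,v}(x),\ \omega_{j,v}(y)=a+O(1),\qquad \omega_{j,v}(z)\ge2a+b-O(K),\\
\omega_{j,v}(xfuf'),\ \omega_{j,v}(fuf'y)\le a+b+O(1).
\end{gather*}
Also $\omega_{j,v}(xfuf')\ge\omega_{j,v}(z)-\omega_{j,v}(y)\ge a+b-O(K)$. Note that $a$ and $b$ do not depend on $x,y$.

\emph{Recovering the pieces.} Suppose that another pair $x',y'\in A$ gives the same $f$, $f'$ and $z$. By the estimates above, Lemma~\ref{l.diamond} applies with $\Theta=e^{O(K)\tau}$ to both of the equalities
$$
x\,(fuf'y)=x'\,(fuf'y'),\qquad (xfuf')\,y=(x'fuf')\,y' .
$$
So $x^{-1}x'$ and $(fuf')^{-1}x^{-1}x'(fuf')$ have norm at most $e^{O(K)\tau}$ at every $v\in\Sigma$. Put $c=f^{-1}x^{-1}x'f$. By Lemma~\ref{l.height}(4) and (1), both $c$ and $u^{-1}cu$ have height $O(K)\tau$. We take $C_2$ to be at least the constant in this last estimate. Then $c$ is scalar by the choice of $u$, so $c=1$. Hence $x=x'$ and $y=y'$.

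The map $(x,y)\mapsto z$ is therefore at most $|F|^2$-to-one. Its image lies in $S^{2m+m_1}$ for a constant $m_1$. Together with~\eqref{e.A}, this proves the proposition.
\end{proof}

Put $\beta(m)=\log|S^{m-m_1}|$ for $m>m_1$. Proposition~\ref{p.glue} gives
$$
\frac{\beta(m)}m\le\frac{\beta(2m)}{2m}+\frac{C\log(Cm)}{m}.
$$
Iterating, and using $\beta(m)/m\to\log e(S)$, we obtain
\begin{equation}\label{e.nf}
|S^m|\le(Cm)^Ce(S)^{m+C}\qquad\text{for all }m\ge1,
\end{equation}
where $C$ depends only on $\fg,D,N$.

\subsection{Proof of Theorem~\ref{m.3}}
Since $\ker\rho$ is finite, we may assume that $\Gamma\subset\Aut(\fg)$. Let $R$ be a finitely generated ring containing the entries of $\Gamma$, and take $D,N$ from Lemma~\ref{l.spec}. Let $M$ be a common multiple of the orders of the torsion elements of $\GL_n(k)$, over all number fields $k$ of degree at most $D$.

Fix a dense set $S\subset\Gamma$ and $m\ge1$. Inside $\langle S\rangle\cap G$, choose a basis of $\End(V)$ and an element $\gamma$ with $\gamma^M\ne1$. Apply Lemma~\ref{l.spec} to a suitable product of non-zero elements of $R$. We get $\varphi:R\to\cO_k[1/N]$ that is injective on $S^m$, maps the chosen basis to a basis, and satisfies $\varphi(\gamma)^M\ne1$.

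The subgroup $\varphi(\langle S\rangle\cap G)$ of $G$ is then infinite, and it acts irreducibly on $V=\fg$. The Lie algebra of its Zariski closure is a non-zero invariant subspace, so it equals $\fg$. Hence $\varphi(S)$ is dense. By~\eqref{e.nf},
$$
|S^m|=|\varphi(S)^m|\le(Cm)^Ce(\varphi(S))^{m+C}\le(Cm)^Ce(S)^{m+C}.
$$
The constant depends only on $\fg,D,N$, and hence only on $\Gamma$.\qed

\section{Lower bound on the fibers of a quotient}\label{s.7}
In this section we prove Theorem~\ref{m.2}. The parameters of Section~\ref{s.3} are no longer used. Since $\ker\rho$ is finite, we may assume that $\Gamma\subset\Aut(\fg)$ and $H\ne\{1\}$.

Put $\Gamma_0=\Gamma\cap G$ and $H_0=H\cap G$. If $H_0$ were trivial, then $H$ would commute with $\Gamma_0$, hence with $G$, and so $H$ would be trivial. Thus the Zariski closure of $H_0$ is a non-trivial normal subgroup of $G$. That is, $H_0$ is Zariski dense in $G$.

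\subsection{Absolute values}
For an absolute value $v$ on $\CC$, we write $\CC_v$ for the completion and $\|\cdot\|_v$ for supremum norms in fixed bases. Recall that every absolute value on a finitely generated subfield extends to $\CC$.

\begin{lemma}\label{l.places}
There are a finite set $\cV$ of absolute values on $\CC$ and $\vep>0$ such that:
\begin{enumerate}
\item for each $v\in\cV$, some element of $\Gamma_0$ has an eigenvalue $\mu$ with $|\mu|_v>1$;
\item for each $c\in\Gamma_0\setminus\{1\}$ there is $v\in\cV$ with $\|c-1\|_v\ge\vep$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $R$ be the $\QQ$-algebra generated by the traces of the elements of $\Gamma_0$. It is finitely generated, because the traces of all words in a finite set of matrices are polynomials over $\QQ$ in the traces of words of bounded length~\cite{Pr}. Choose a basis $b_1,\dots,b_{n^2}\in\Gamma_0$ of $\End(V)$. An element $c$ is determined by the numbers $\tr(cb_i)$.

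Suppose first that $R$ is not algebraic over $\QQ$. Then $R$ is finite over a polynomial ring $\QQ[t_1,\dots,t_s]$ with $s\ge1$. The absolute value $2^{\deg}$ has finitely many extensions to the fraction field of $R$. Extend each of them to $\CC$, and call the resulting set $\cV$. These absolute values are ultrametric and trivial on $\QQ$. Since $|t_1|_v>1$, some trace has absolute value greater than $1$ at $v$, and (1) follows.

The norm of a non-zero $a\in R$ over $\QQ(t_1,\dots,t_s)$ is a non-zero polynomial, so $|a|_v\ge1$ for some $v\in\cV$. Applying this to a non-zero $a=\tr((c-1)b_i)$ gives (2).

Suppose next that $R=k$ is a number field. By Lemma~\ref{l.spec}, all traces lie in $\cO_k[1/N]$ for some $N$. Let $\Sigma$ be as in (H3), with each place extended to $\CC$. Let $\cV\subset\Sigma$ be the set of places at which (1) holds. At the other places of $\Sigma$ all traces are bounded. If $\|c-1\|_v\le1$ for every $v\in\cV$, then the numbers $\tr(cb_i)\in\cO_k[1/N]$ are bounded at all places of $\Sigma$. Only finitely many $c\in\Gamma_0$ have this property. So $\cV$ is non-empty, and (2) holds for small $\vep$.
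\end{proof}

\subsection{A finite family of displaced sets}
\begin{lemma}\label{l.balls}
There are a finite set $F_0\subset H_0$ and a finite family $\cB$, where each $B\in\cB$ is a subset of a projective space $\mathbb P_B$ on which $\Gamma_0$ acts, such that:
\begin{enumerate}
\item for each $B\in\cB$ and $\zeta\in\mathbb P_B$ there is $r\in F_0$ with $r\zeta\in B$;
\item for each $c\in\Gamma_0\setminus\{1\}$ there is $B\in\cB$ with $cB\cap B=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $v\in\cV$. We claim that some $r_0\in H_0$ has an eigenvalue of absolute value greater than $1$ at $v$. If not, the traces of $H_0$ are bounded. Since $H_0$ spans $\End(V)$, it is then a bounded set. As $\Gamma_0$ normalizes $H_0$, its action by conjugation on $\End(V)$ is uniformly bounded. So all eigenvalues of any given $g\in\Gamma_0$ have the same absolute value, which is $1$ because $\det g=1$. This contradicts Lemma~\ref{l.places}(1).

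Let $j$ be the number of eigenvalues of $r_0$ of maximal absolute value. On $\wedge^jV$, the element $r_0$ has a simple eigenvalue $\mu$ that strictly dominates all the others, and $|\mu|_v>1$. Let $W_v$ be the irreducible $G$-submodule of $\wedge^jV\otimes\CC_v$ in which $\mu$ occurs. It is non-trivial. On $W_v$, the operators $\mu^{-p}r_0^p$ converge to a rank one projection $\eta(\cdot)\,\xi$ as $p\to\infty$.

The representation of $G$ on $\End(W_v)$ by conjugation is faithful, hence a closed immersion. So if $c\in G$ acts on $W_v$ by an operator close to a scalar, relative to its norm, then $\|c-1\|_v$ is small. By Lemma~\ref{l.places}(2), there is $\vep_1>0$ such that every $c\in\Gamma_0\setminus\{1\}$ satisfies
\begin{equation}\label{e.margin}
\operatorname{dist}\big(c|_{W_v},\ \CC_v\cdot1\big)\ge\vep_1\|c|_{W_v}\|_v\qquad\text{for some }v\in\cV .
\end{equation}

Suppose that every vector of $\Gamma_0\xi$ is an eigenvector of $a\in\End(W_v)$. Then the irreducible set $G\xi$ lies in the union of the eigenspaces of $a$, hence in one of them. Since $G\xi$ spans $W_v$, the operator $a$ is scalar. The conditions $a\theta\wedge\theta=0$ are linear in $a$, so a finite subset $\Xi_v\subset\Gamma_0\xi$ already has this property. All norms on $\End(W_v)/\CC_v$ are equivalent, so for some $\vep_2>0$,
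$$
\max_{\theta\in\Xi_v}\|a\theta\wedge\theta\|_v\ge\vep_2\operatorname{dist}(a,\CC_v\cdot1)\qquad\text{for all }a\in\End(W_v).
$$

For $\theta\in\Xi_v$, let $B(\theta)\subset\mathbb P(W_v)$ be the set of lines spanned by vectors within distance $\vep_3$ of $\theta$. If $c$ and $v$ satisfy~\eqref{e.margin}, then $\|c\theta\wedge\theta\|_v\ge\vep_1\vep_2\|c|_{W_v}\|_v$ for some $\theta\in\Xi_v$. For all $\theta',\theta''$ within $\vep_3$ of $\theta$, we then have
$$
\|c\theta'\wedge\theta''\|_v\ge(\vep_1\vep_2-C'\vep_3)\,\|c|_{W_v}\|_v ,
$$
with $C'$ independent of $c$. We choose $\vep_3>0$ so small that the right-hand side is positive. Then $cB(\theta)\cap B(\theta)=\emptyset$. So the family $\cB=\{B(\theta):v\in\cV,\ \theta\in\Xi_v\}$ satisfies (2).

For (1), write $\theta=g\xi$ with $g\in\Gamma_0$, and put $r_1=gr_0g^{-1}\in H_0$ and $\eta_1=\eta\circ g^{-1}$. Since $H_0$ acts irreducibly on $W_v$, there is a finite set $F_1\subset H_0$ such that the forms $\eta_1\circ f$, $f\in F_1$, span $W_v^*$. So for every vector $\zeta$ of norm one there is $f\in F_1$ with $|\eta_1(f\zeta)|_v$ bounded below, uniformly in $\zeta$. For this $f$, the vector $\mu^{-p}r_1^pf\zeta/\eta_1(f\zeta)$ tends to $\theta$ as $p\to\infty$, again uniformly in $\zeta$. Hence, for one large $p$, the finite set $r_1^pF_1$ satisfies (1) for $B(\theta)$. Let $F_0$ be the union of these finite sets.
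\end{proof}

The important feature of the next lemma is that the set $F_2$ is chosen before $Q$.

\begin{lemma}\label{l.expand}
There is a finite set $F_2\subset H_0$ with the following property. For every $Q>0$ there is $M$ such that, for all finite sets $X\subset\Gamma$ and $P\subset H_0$ with $|X|\ge M$,
$$
\big|\{xrx^{-1}g:\ x\in X,\ r\in F_2,\ g\in P\}\big|\ge Q\,|P| .
$$
\end{lemma}
\begin{proof}
Assume first that $X\subset\Gamma_0$. By Lemma~\ref{l.balls}(2), we can color each pair $\{x,x'\}\subset X$ with a set $B\in\cB$ such that $xB\cap x'B=\emptyset$. If $X$ is large enough in terms of $Q$, Ramsey's theorem gives one $B\in\cB$ and a subset $X'\subset X$, with $|X'|\ge Q|F_0|$, such that the sets $xB$, $x\in X'$, are pairwise disjoint.

Fix $\zeta\in\mathbb P_B$. For $x\in X'$ and $g\in P$, Lemma~\ref{l.balls}(1) gives $r\in F_0$ with $rx^{-1}g\zeta\in B$. The element $xrx^{-1}g$ sends $\zeta$ into $xB$, so it determines $x$. Together with $r$, it also determines $g$. We therefore obtain at least $|X'||P|/|F_0|\ge Q|P|$ distinct elements.

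In general, let $t$ range over representatives of the right cosets of $\Gamma_0$ in $\Gamma$, and put $F_2=\bigcup_tt^{-1}F_0t$. At least $|X|/6$ elements of $X$ have the form $x=x't$, with $x'\in\Gamma_0$ and the same $t$. Since $x(t^{-1}rt)x^{-1}=x'rx'^{-1}$, the first case applies.
\end{proof}

\subsection{Proof of Theorem~\ref{m.2}}
Choose $\ell$ with $F_2\subset S^\ell$, then $Q>e(S)^\ell$, and then $M$ as in Lemma~\ref{l.expand}. Applying that lemma $p$ times, starting from $P=\{1\}$, we see that
\begin{equation}\label{e.prod}
\big|\{x_1r_1x_1^{-1}\cdots x_pr_px_p^{-1}:\ x_i\in X_i,\ r_i\in F_2\}\big|\ge Q^p
\end{equation}
for any sets $X_1,\dots,X_p\subset\Gamma$ with $M$ elements each. Taking all $X_i$ equal shows that $e(S)>1$. This proves the theorem when $\Gamma/H$ is finite.

Suppose that $\Gamma/H$ is infinite. Its sphere of radius $pM$ has at least $e(\bar S)^{pM}$ elements. Represent each such element $\bar g$ by a word $s_1\cdots s_{pM}$ in $S$. The prefixes $g_j=s_1\cdots s_j$ are distinct, since their images in $\Gamma/H$ have distinct lengths. Let $X_i=\{g_j:(i-1)M<j\le iM\}$.

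Multiply the elements in~\eqref{e.prod} on the right by $g_{pM}$. Each product is the word $s_1\cdots s_{pM}$ with $r_i$ inserted after the prefix $x_i$, for $i=1,\dots,p$. So it lies in $S^{p(M+\ell)}$ and projects to $\bar g$. Summing over $\bar g$ gives
$$
|S^{p(M+\ell)}|\ge Q^p\,e(\bar S)^{pM}.
$$
Letting $p\to\infty$, we get $e(S)^{M+\ell}\ge Q\,e(\bar S)^M$. Since $Q>e(S)^\ell$, this forces $e(S)>e(\bar S)$.\qed

\section{Proof of Theorem~\ref{m.1}}\label{s.8}
It is enough to prove the last assertion of the theorem. Let $(S_i)$ be a sequence of pairwise non-isomorphic dense subsets of $\Gamma$. If $e(S_i)$ is unbounded there is nothing to prove, so we assume that it is bounded. We follow the outline (I)--(III) of~\cite{FS}, with a generic point of an algebraic variety in the role of the limit group.

\subsection{The limit group}
By Theorem~\ref{m.3} with $m=1$, the cardinalities $|S_i|$ are bounded. Passing to a subsequence, we may assume that they all equal $s$. Embed $\Gamma$ in $\mathbf A=\GL_d\times\Aut(\fg)$ by $g\mapsto(g,\rho(g))$, so that $\rho$ becomes the second projection. Enumerate $S_i$ as a point $\sigma_i\in\mathbf A^s$.

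Let $K_0\subset\CC$ be a countable algebraically closed field containing the entries of $\Gamma$. Let $Y\subset\mathbf A^s$ be minimal among the Zariski closed sets, defined over $K_0$, that contain $\sigma_i$ for infinitely many $i$. By minimality, $Y$ is irreducible. We discard the terms that are not in $Y$. Let $\sigma_\infty\in Y(\CC)$ be a generic point over $K_0$. Every polynomial equation over $K_0$ then satisfies the following alternative:
\begin{equation}\label{e.dich}
\begin{gathered}
\text{either it holds on all of $Y$,}\\
\text{or it fails at $\sigma_\infty$ and at all but finitely many $\sigma_i$.}
\end{gathered}
\end{equation}

Let $S_\infty$ be the set of coordinates of $\sigma_\infty$, and let $\Gamma_\infty=\langle S_\infty\rangle$. We apply~\eqref{e.dich} to the equations $w=1$, where $w$ is a word in the coordinates. It shows that $S_\infty$ is symmetric and contains $1$. It also shows that $\sigma_\infty\mapsto\sigma_i$ defines an epimorphism
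$$
\psi_i:\Gamma_\infty\to\langle S_i\rangle,\qquad \psi_i(S_\infty)=S_i,
$$
and that, for each $m$, the map $\psi_i$ is injective on $S_\infty^m$ for all large $i$.

\begin{lemma}\label{l.limit}
The group $\Gamma_\infty$ is of simple type, and every $\psi_i$ is injective on $\Gamma_\infty\cap\ker\rho$.
\end{lemma}
\begin{proof}
Let $Z=\Gamma\cap\ker\rho$, which is a finite group. If $\rho(w(\sigma_\infty))=1$ for a word $w$, then $w(\sigma_i)\in Z$ for all $i$. Some value $z\in Z$ occurs infinitely often, so $w=z$ on all of $Y$ by~\eqref{e.dich}. Hence $\Gamma_\infty\cap\ker\rho\subset Z$, and each $\psi_i$ is the identity on this group.

Fix an index $i$ and a degree $\delta$. Since $S_i$ is dense, there are words $w_1,\dots,w_q$ such that the points $\rho(w_j(\sigma_i))$ lie in $G$ and the evaluations at these points form a basis of $\cF_\delta^*$. Since $Y$ is connected, $\rho\circ w_j$ maps all of $Y$ into $G$. The linear independence is expressed by a determinant defined over $K_0$. It is non-zero at $\sigma_i$, hence also at $\sigma_\infty$. So no non-zero function in $\cF_\delta$ vanishes on $\rho(\Gamma_\infty)\cap G$. As $\delta$ is arbitrary, this group is Zariski dense in $G$.
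\end{proof}

\subsection{Convergence from below}
Since $\psi_i$ is onto, $e(S_i)\le e(S_\infty)$. For fixed $m$ and large $i$, Theorem~\ref{m.3} applied in $\Gamma$ gives
$$
e(S_\infty)^m\le|S_\infty^m|=|S_i^m|\le(Cm)^Ce(S_i)^{m+C}.
$$
Letting $i\to\infty$ and then $m\to\infty$, we conclude that $e(S_i)\to e(S_\infty)$.

If two of the maps $\psi_i$ were injective, the corresponding sets $S_i$ would be isomorphic. So $\ker\psi_i\ne\{1\}$ for all but at most one $i$. By Lemma~\ref{l.limit}, a non-trivial $\ker\psi_i$ is not contained in $\ker\rho$. Theorem~\ref{m.2}, applied to $\Gamma_\infty$, then gives $e(S_i)<e(S_\infty)$.

Thus $e(S_i)$ converges to a number that is strictly larger than all but at most one of its terms. Such a sequence has a strictly increasing subsequence. This proves Theorem~\ref{m.1}.\qed

\begin{proof}[Proof of Corollary~\ref{c.lattice}]
We use standard facts about lattices, for which see~\cite{Ra}. The group $\Gamma$ is finitely generated. Let $\mathfrak h$ be a simple factor of the Lie algebra of the ambient group. Take $\fg=\mathfrak h$ if $\mathfrak h$ is complex, and $\fg=\mathfrak h\otimes\CC$ otherwise. The adjoint action gives $\rho:\Gamma\to G$, whose image is Zariski dense by Borel's density theorem. Since $\Gamma$ is irreducible, $\ker\rho$ is central in the ambient group, and hence finite. So $\Gamma$ is of simple type, and Theorem~\ref{m.1} applies.
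\end{proof}

\begin{remark}\label{r.product}
Let $\Gamma$ be the direct product of the free groups on $\{a,b\}$ and on $\{x,y,z\}$. It embeds as a Zariski dense subgroup of $\SL_2\times\SL_2$. For $j\ge2$, let
$$
S_j=\{1,a^{\pm1},b^{\pm1},a^{\pm j},x^{\pm1},y^{\pm1},z^{\pm1}\}.
$$
The growth rate of $S_j$ is the larger of the growth rates in the two factors. These are at most $5$ and exactly $5$, so $e(S_j)=5$ for all $j$. The set $S_j$ contains a non-trivial element together with its $j$-th power. A given finite subset of a torsion-free group has this property for only finitely many $j$. So the sets $S_j$ represent infinitely many isomorphism classes, and Theorem~\ref{m.1} fails for $\Gamma$.
\end{remark}

\end{document}
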